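\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}

\title{Absolutely Continuous Spectrum on Long Range Percolation Clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
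We prove that the transition operator of simple random walk on the infinite cluster of long range percolation on $\Z^d$ has absolutely continuous spectrum. This holds for every $d\ge1$ and every decay exponent $s\in(d,3d/2)$, provided the long edges are sufficiently numerous and spread out. The mean degree is finite. The same is true of the adjacency operator, and in both cases the spectral measure at the origin is close to the semicircle law in total variation. When an i.i.d.\ potential with a bounded density is added, the spectrum on the cluster is purely absolutely continuous in a central interval and pure point at high energy. The model therefore has an Anderson transition.
\end{abstract}
\maketitle

\section{Introduction}

A random graph poses two transport problems: how a random walk spreads on it, and whether waves propagate on it. Both concern the spectral measure of the same operator. Heat kernel estimates describe this measure near the top of the spectrum. Propagation of waves depends on its type in the bulk, where absolutely continuous spectrum corresponds to extended states and pure point spectrum to Anderson localization.

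We study Long Range Percolation (LRP) on $\Z^d$, in which each pair $x,y$ is joined independently with probability $p_{x,y}\approx\beta|x-y|^{-s}$, where $s>d$. The first problem has received much attention for this model. Crawford and Sly \cite{CS1} proved that for $s<(d+2)\wedge 2d$ the return probability of Simple Random Walk (SRW) is at most $n^{-d/(s-d)}$ up to logarithms. Lower bounds were given by Can, Croydon and Kumagai \cite{CCK}, and stable scaling limits by Crawford and Sly \cite{CS2} and Berger and Tokushige \cite{BT}. Among the motivations given in \cite{CS1} are the links of the subject to Anderson localization and to random matrices. This paper takes up that second problem.

Let us recall some earlier work on it. Percolation clusters carry finitely supported eigenfunctions \cite{CCFST}, so some point spectrum is to be expected. The density of states of LRP was constructed in \cite{ASV}. Bordenave, Sen and Vir\'ag \cite{BSV} showed that the density of states of supercritical percolation on $\Z^2$ has a continuous part, but this does not distinguish extended from localized states. Absolutely continuous spectrum is known for the Anderson model on trees \cite{Klein,AW}, and Arras and Bordenave \cite{AB} proved it for Poisson Galton--Watson trees of large mean degree. These proofs use an exact recursion, which is destroyed by cycles. An LRP cluster is amenable and has cycles on every scale.

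For dense random matrices whose variances decay like $|x-y|^{-s}$, physicists predict delocalization when $s<2d$ \cite{Lev,MFDQS}. Von Soosten and Warzel \cite{vSW} studied a Gaussian hierarchical version. For slow decay they obtained delocalized eigenvectors, and spectral measures that are H\"older continuous of every order less than one. Delocalization is also known for band matrices whose band width grows with the volume, see for example \cite{YY}. The works \cite{AB} and \cite{vSW} are the closest to ours. We know of no earlier proof of absolutely continuous spectrum for an LRP cluster.

\subsection{Statement of Main Results}

As in \cite{CS1}, the probabilities $p_{x,y}$ are symmetric and translation invariant, and for some $L\ge1$,
\begin{equation}\label{e:model}
p_{x,y}=1-e^{-\beta|x-y|^{-s}}\qquad\text{for }|x-y|\ge L .
\end{equation}
There is at most one infinite cluster \cite{AKN,GKN}, denoted $\mathcal C^\infty$. The mean number of long edges at a vertex is measured by
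\[
\lambda:=\beta\sum_{|y|\ge L}|y|^{-s}.
\]
Let $A$ be the adjacency operator, and let $P$ be the transition operator of SRW, set to zero at isolated vertices. Let $(V_x)$ be bounded i.i.d.\ real variables, independent of the graph. The choice $V\equiv0$ is allowed. We treat two operators at once:
\[
\text{(P)}\quad \HH=\lambda^{1/2}P,\qquad\qquad
\text{(H)}\quad \HH=\lambda^{-1/2}(A+V).
\]
In case (P) the operator is self-adjoint for the degree measure, and we put $V\equiv0$. Let $\nu$ be the spectral measure of $\HH$ for the unit vector supported at the origin. Let $\rho_{\rm sc}$ be the semicircle law, with density $(2\pi)^{-1}\sqrt{4-E^2}$ on $[-2,2]$.

\begin{maintheorem}\label{T:ac}
Let $d\ge1$ and $s_1\in(d,3d/2)$. There is a constant $C_0=C_0(d,s_1)$ such that for each $\delta\in(0,1)$ there is $\eps>0$ with the following property. Suppose that $s\in(d,s_1]$ and
\begin{equation}\label{e:hyp}
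\lambda\ge\frac1\eps,\qquad \beta\ge\frac1\lambda,\qquad L\ge\lambda^{C_0},\qquad
\sum_{|y|<L}p_{0,y}\le\eps\lambda,\qquad |V_0|\le\eps\sqrt\lambda .
\end{equation}
Then, in both cases {\rm(P)} and {\rm(H)},
\[
\E\,\|\nu-\rho_{\rm sc}\|_{\rm TV}\le\delta .
\]
Moreover, there is a deterministic set $\Sigma\subset[-2,2]$ of Lebesgue measure at least $4-3\delta$ which almost surely lies, up to a null set, in the essential support of the absolutely continuous spectrum of $\HH$ on $\mathcal C^\infty$.
\end{maintheorem}

Here $\|\nu-\rho\|_{\rm TV}=\sup_B|\nu(B)-\rho(B)|$. Thus the absolutely continuous part of $\nu$ has mean mass at least $1-\delta$. Two families of models satisfy \eqref{e:hyp}.

\emph{Spread-out models.} Fix any $s\in(d,3d/2)$, a bounded potential and a finite range short part, for instance all nearest neighbor edges. Take $\lambda$ large, then $L$ large, and let these determine $\beta$. For $d\ge4$ this covers every exponent considered in \cite{CS1}. For $d\ge5$ it includes exponents $s>d+2$, for which the steps of the walk have finite variance.

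\emph{The standard model.} Let $p_{x,y}=1-e^{-\beta|x-y|^{-s}}$ for all $x\ne y$, with any fixed $\beta>0$. Then \eqref{e:hyp} holds whenever $s$ is close enough to $d$. Indeed, with $L=(s-d)^{-2C_0}$, the quantity $\lambda$ is of order $(s-d)^{-1}$, while the sum in \eqref{e:hyp} is of order $\log L$.

A potential with a density removes the exceptional energies. We say that {\bf(D)} holds if we are in case (H) and $V_0$ has a density bounded by $\lambda$.

\begin{maintheorem}\label{T:trans}
Assume the hypotheses of Theorem \ref{T:ac} and {\rm(D)}. Then there is $E_0<\infty$ such that the following hold almost surely for $\HH$ on $\mathcal C^\infty$.
\begin{enumerate}
\item The spectrum contains $[-2+\delta,2-\delta]$ and is purely absolutely continuous there.
\item The spectrum in $\{|E|>E_0\}$ is nonempty and pure point.
\end{enumerate}
\end{maintheorem}

The second part is an adaptation of the fractional moment method \cite{AM}. The main contribution is the first part, together with Theorem \ref{T:ac}.

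We expect both theorems to extend to $s<2d$, but our proof stops at $3d/2$. It also does not treat the standard model with $s$ fixed and $\beta$ large, and it says nothing about finite range models.

\subsection{Proof Outline}

We must control the diagonal resolvent entry $G_{00}(z)$ uniformly as $\im z\downarrow0$. Seen from one endpoint, a very long edge looks like a connection to an independent copy of the graph. We call such a connection a \emph{lead}. It contributes a complex number to the diagonal of the operator. The plan is to replace the long edges by leads, one length scale at a time, starting from the longest.

Replacing the edges of length about $r$ requires a \emph{damping} $i\eta$ on the diagonal, and the error is governed by $r^{-d/2}/\eta$. The damping we start with is far too small for the shorter scales. However, the leads already created have density about $r^{d-s}$, and they absorb waves if their imaginary parts are of order one. Because they are sparse, they give no bound on the norm of the resolvent. The key observation is that they nevertheless allow us to raise $\eta$ almost to $r^{d-s}$, with little effect on the law of $G_{00}$. The errors are then summable over scales if $r^{-d/2}\ll r^{d-s}$, that is, if $s<3d/2$.

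At each stage the new leads are given the law of the resolvent of the current system. For this reason errors add and are never amplified. When no long edges remain, we have an approximate recursion for the law of $G_{00}$. It shows that if the leads are moderately absorbing, then $G_{00}$ is very close to the Stieltjes transform of $\rho_{\rm sc}$. Continuity in $\im z$ closes the argument.

Several ingredients are borrowed. Treating edges in stages according to length, with a mean field comparison for the long ones, is the strategy of \cite{CS1}. The final recursion is the cavity equation of \cite{AAT}. The exchange of edges for leads resembles the interpolation of Franz and Leone \cite{FL} for diluted spin glasses, and our descent through scales is a sparse counterpart of the characteristic flow in \cite{vSW}. Concentration through finite rank perturbations and continuity in $\im z$ are familiar from random matrix theory \cite{BG,ESY}.

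Section \ref{S:leads} carries out the descent through scales in finite volume. Section \ref{S:stab} analyzes the final recursion, and Section \ref{S:proofs} proves the two theorems.

\section{Graphs with Leads}\label{S:leads}

Fix $d,s_1,\delta$ and assume \eqref{e:hyp}, with $\eps$ small in terms of these. Put $t=\lambda^{-1/2}$. In this section $C$ denotes a positive quantity bounded by a power of $\lambda$ whose exponent depends only on $d$ and $s_1$. The constant $C_0$ is chosen at the end of the section.

Let $m(z)$ be the Stieltjes transform of $\rho_{\rm sc}$ on the upper half plane $\C_+$. It satisfies $m^2+zm+1=0$ and $|m|\le1$. Choose $a=a(\delta)\in(0,1/4]$ so that $\im m\ge4a$ on
\[
\cR:=\{z:\ |\re z|\le2-\delta,\ 0<\im z\le1\},
\]
and let $\cG:=\{\zeta\in\C:|\zeta|\le2,\ \im\zeta\ge a\}$. Since $\eps$ is small, constants depending only on $a$ are at most $\lambda$.

Let $r_k=2^kL$. We work on a torus $\T=\Z^d/\lceil8r_K\rceil\Z^d$ with $n$ vertices, where $K$ is large. A \emph{system} $\cS$ consists of a number $\eta\in(0,1]$, called the damping, and three independent random objects:
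\begin{itemize}
\item a translation invariant independent bond percolation on $\T$, with mean degree at most $2\lambda$ and adjacency matrix $A$;
\item the potential $(V_x)_{x\in\T}$;
\item at each vertex, independently, a Poisson process of \emph{leads} with a common finite intensity measure $\Lambda$. A lead is an analytic function $\zeta:\C_+\to\C_+$.
\end{itemize}
Let $\deg x$ be the number of edges and leads at $x$. Set
\[
\text{(P)}\quad w_x=t^2\max(\deg x,1),\quad b_x=t^2\one\{\deg x\ge1\};\qquad
\text{(H)}\quad w_x=1,\quad b_x=0 .
\]
Thus $b_x$ is the increase in $w_x$ when one more edge or lead is attached to $x$. For $z\in\C_+$ define
\begin{equation}\label{e:G}
S_x=zw_x-tV_x+i\eta+t^2\sum_{\zeta\text{ at }x}\zeta(z),\qquad G=(tA-\diag S)^{-1}.
\end{equation}
The matrix $G$ is complex symmetric. For $\im\zeta\ge0$ let
\[
\zeta_x=\bigl(G_{xx}^{-1}-b_xz\bigr)^{-1},\qquad \psi_x(\zeta)=\bigl(\zeta_x^{-1}-t^2\zeta\bigr)^{-1}.
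\]
We write $\mu_\cS$ for the law of the random function $z\mapsto\zeta_0(z)$. A \emph{test function} is a real $C^2$ function $f$ on $\C$, supported in $\{|\zeta|\le\lambda\}$, with $\|f\|_{C^2}\le\lambda$. With $z$ understood, we abbreviate $\E f(G_{00}(z))$ in the system $\cS$ to $\E_\cS f$.

Let $\cS_0$ be LRP on $\T$ with the edges of length at least $2r_K$ omitted and with no leads. Its damping $\eta_K$ is given in \eqref{e:param} below, and tends to $0$ as $K\to\infty$. In this system put
\[
X_K(z)=\E\bigl[|G_{00}(z)-m(z)|\wedge1\bigr].
\]

\begin{theorem}\label{T:chain}
For all large $K$ there are a finite family $\mathfrak S$ of systems, containing $\cS_0$ and a system $\cS_*$, and a set $\cB_K\subset\R$, with the following properties.
\begin{enumerate}
\item The Lebesgue measure of $\cB_K$ is at most $1/\lambda$. Under {\rm(D)} it is empty.
\item The system $\cS_*$ retains only the edges of length less than $L$, and its damping is at most $1/\lambda$. Its lead intensity is $\lambda'\bar\mu$, where $\lambda-1\le\lambda'\le\lambda$ and $\bar\mu$ is a convex combination of the laws $\mu_\cS$, $\cS\in\mathfrak S$.
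\item Let $z\in\cR$ with $\re z\notin\cB_K$, and suppose that $\im z=1$ or $X_K(z)\le a/10$. Then for all test functions $f$ and all $\cS,\cS'\in\mathfrak S$,
\[
|\E_\cS f-\E_{\cS'}f|\le\lambda^{-2}.
\]
If $X_K(z)\le a/10$, then also $\bar\mu\{\zeta(z)\in\cG\}\ge1/2$.
\end{enumerate}
\end{theorem}

We first collect some facts about $G$. Since $(G-G^*)/2i=G^*\diag(\im S)G$, we have Ward's identity
\begin{equation}\label{e:ward}
\im G_{xx}=\sum_o|G_{ox}|^2\im S_o .
\end{equation}
As $\im S_o\ge\eta+t^2\im z$, we also have
\begin{equation}\label{e:basic}
\|G\|\le\frac1\eta,\qquad \sum_o|G_{ox}|^2\le\frac{|G_{xx}|}\eta,\qquad \im(-G_{xx}^{-1})\ge\im S_x .
\end{equation}
Suppose that one edge is changed, or that the potential and leads at one vertex are changed, and let $G'$ be the new matrix. Then $G'-G$ has rank at most $2$ and norm at most $2/\eta$. Its trace norm bounds the sum of the moduli of its diagonal entries, so
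\begin{equation}\label{e:rank}
\sum_o|G'_{oo}-G_{oo}|\le4/\eta .
\end{equation}
Attaching a lead with value $\zeta$ at $x$ increases $S_x$ by $\sigma=b_xz+t^2\zeta$. In this case
\begin{equation}\label{e:lead}
\begin{gathered}
G'_{ox}=\frac{G_{ox}}{1-\sigma G_{xx}},\qquad G'_{xx}=\psi_x(\zeta),\qquad
G'_{oo}=G_{oo}+\tau_x(\zeta)G_{ox}^2,\\
\text{where}\quad\tau_x(\zeta):=\frac{\sigma}{1-\sigma G_{xx}}=\sigma+\sigma^2\psi_x(\zeta).
\end{gathered}
\end{equation}

Large diagonal entries cannot be excluded at every energy, and we account for them with harmonic majorants. An \emph{error function of size $c$} is a nonnegative harmonic function $u$ on $\C_+$ with $u(z)\le c/\im z$. Under (D) we require in addition that $u\le c$. Sizes add when error functions are added. Such a $u$ is the Poisson integral of a measure of mass at most $\pi c$. By the Hardy--Littlewood maximal inequality, there is an absolute constant $c_0$ such that
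\begin{equation}\label{e:max}
\bigl|\{E:\sup_{\theta>0}u(E+i\theta)>h\}\bigr|\le c_0c/h\qquad(h>0).
\end{equation}

\begin{lemma}\label{L:res}
In any system let $\xi$ be one of $G_{00}$, $\zeta_0$, $\psi_0(\zeta_y)$ or $\psi_0(\zeta')$, where $y\in\T$ and $\zeta'$ is an independent sample from $\mu_\cS$. Then $\E\im\xi(z)$ is an error function of size $C$. For $M\ge1$, the probability $\PP(|\xi(z)|>M)$ is bounded by an error function of size $C/M$.
\end{lemma}

\begin{proof}
The function $\xi$ is analytic. By \eqref{e:basic}, $\im(-1/\xi)\ge\im S_0\ge t^2\im z$, so $\im\xi>0$ and $|\xi|\le\lambda/\im z$. The harmonic function
\[
\im\frac{\xi}{M-i\xi}=\frac{M\im\xi+|\xi|^2}{|M-i\xi|^2}
\]
is nonnegative and at most $|\xi|/M$, and it is at least $1/4$ when $|\xi|>M$. Taking expectations proves the lemma, except for the additional requirement under (D).

For that, fix $z$ and all variables other than $V_0$. Then $\xi$ extends analytically in $V_0$ to the closed lower half plane, where $\im(-1/\xi)\ge t|\im V_0|$. So $\im\xi$ and $M\im(\xi/(M-i\xi))$ are nonnegative harmonic functions of $V_0$, bounded by $1/(t|\im V_0|)$. Their integrals over $V_0\in\R$ are therefore at most $\pi/t$. The density of $V_0$ is at most $\lambda$, and the claim follows.
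\end{proof}

\subsection{Step 1: Trading Edges for Leads}

Fix a system $\cS$ with damping $\eta$, and let $z\in\cR$. Let $q(x,y)$ be a symmetric, translation invariant probability kernel on $\T$ with $q(x,x)=0$. Put
\[
\kappa=\eta^{-1}(\max q)^{1/2}.
\]
By Cauchy--Schwarz, for every matrix $Q$ and all $o,x$,
\begin{equation}\label{e:avg}
\sum_yq(x,y)|Q_{oy}|\le\kappa\,\eta\,\|Q\| .
\end{equation}
We begin by showing that the values $\zeta_y$ seen through the kernel $q$ have a nearly deterministic empirical law.

\begin{lemma}\label{L:conc}
Let $M,\ell\ge1$. Let $g:\overline{\C_+}\to[0,1]$ be $\ell$-Lipschitz and supported in $\{|\zeta|\le4M\}$. Then for every $x$,
\[
\Var\Bigl(\sum_yq(x,y)g(\zeta_y)\Bigr)\le CM^4\ell^2\kappa^2 .
\]
\end{lemma}

\begin{proof}
For fixed $b_y$, the derivative of $\zeta_y$ with respect to $G_{yy}$ is $(1+b_yz\zeta_y)^2$. Hence $g(\zeta_y)$ is a $CM^2\ell$-Lipschitz function of $G_{yy}\in\overline{\C_+}$.

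Index the independent variables by $\iota$. There is one for each edge, and one for each vertex, consisting of its potential and its leads. Let $\Delta_\iota(y)$ be the absolute change in $g(\zeta_y)$ when variable $\iota$ is resampled. At most two of the $b_y$ change, so \eqref{e:rank} gives
\[
\sum_y\Delta_\iota(y)\le\Delta:=CM^2\ell/\eta .
\]
The left side vanishes if the variable keeps its value, and the probabilities of a change sum to at most $Cn$. By translation invariance $\sum_\iota\E\Delta_\iota(y)$ does not depend on $y$. Averaging over $y$ shows that it is at most $C\Delta$. The Efron--Stein inequality now bounds the variance by
\[
\sum_\iota\E\Bigl(\sum_yq(x,y)\Delta_\iota(y)\Bigr)^2
\le(\max q)\,\Delta\sum_yq(x,y)\sum_\iota\E\Delta_\iota(y)\le C(\max q)\Delta^2 .\qedhere
\]
\end{proof}

For $h>0$ we form two systems from $\cS$. In $\cS^{\rm edge}$ each pair $\{x,y\}$ is given an additional independent chance $1-e^{-hq(x,y)}$ of being open. In $\cS^{\rm lead}$ the lead intensity is increased by $h\mu_\cS$. Let $p^*$ be the largest probability that a pair with $q(x,y)>0$ is open in $\cS$.

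\begin{lemma}\label{L:trade}
Suppose that $\kappa\le1$ and $M\ge1$. There is an error function $u$ of size $C/M$ such that, for all $z\in\cR$ and all test functions $f$,
\[
|\E_{\cS^{\rm edge}}f-\E_{\cS^{\rm lead}}f|\le\frac{Ch}\eta\bigl(M^5\kappa^{1/4}+p^*+u(z)\bigr)+Ch^2n^2 .
\]
\end{lemma}

\begin{proof}
Let $\Phi=\sum_of(G_{oo})$. Let $D_{xy}$ be the change in $\Phi$ when the edge $xy$ is opened, which is zero if it is open already. Let $F_x(\zeta)$ be the change when a lead with value $\zeta$ is attached to $x$. By \eqref{e:rank},
\begin{equation}\label{e:triv}
|D_{xy}|,\ |F_x(\zeta)|\le C/\eta .
\end{equation}
In each of the two systems the additions form a Poisson process of total intensity at most $hn$. We expand to first order in $h$ and use translation invariance. Writing $\mu$ for the law of $\zeta_0(z)$ in $\cS$, we get
\[
\E_{\cS^{\rm edge}}f-\E_{\cS^{\rm lead}}f
=\frac hn\sum_x\E\Bigl[\frac12\sum_yq(x,y)D_{xy}-\int F_x\,d\mu\Bigr]+O(\lambda h^2n^2).
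\]
Lemma \ref{L:res} provides an error function $u$ of size $C/M$ which bounds
\begin{multline*}
\PP(|G_{00}|>M)+\PP(|\zeta_0|>M)+\PP(|\psi_0(\zeta')|>M)\\
+\sum_yq(0,y)\PP(|\psi_0(\zeta_y)|>M).
\end{multline*}
Since $q$ is symmetric, it is enough to prove that
\begin{align}
\frac1n\sum_{x,y}q(x,y)\,\E\bigl|D_{xy}-F_x(\zeta_y)-F_y(\zeta_x)\bigr|&\le\frac C\eta\bigl(M^5\kappa+p^*+u(z)\bigr),\label{e:I}\\
\E\Bigl|\sum_yq(x,y)F_x(\zeta_y)-\int F_x\,d\mu\Bigr|&\le\frac C\eta\bigl(M^5\kappa^{1/4}+u(z)\bigr).\label{e:II}
\end{align}

\emph{Proof of \eqref{e:I}.} Let $\mathsf G$ be the $2\times2$ block of $G$ on $\{x,y\}$, and let $\mathsf G_0$ be its diagonal part. If $xy$ is closed, opening it adds the block
\[
B=\begin{pmatrix}-b_xz&t\\t&-b_yz\end{pmatrix}
\]
to $G^{-1}$. With $T=B(1+\mathsf GB)^{-1}$, the new diagonal entries are
\begin{equation}\label{e:edge}
G'_{oo}=G_{oo}-T_{xx}G_{ox}^2-T_{yy}G_{oy}^2-2T_{xy}G_{ox}G_{oy}.
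\end{equation}
Let $T_0=B(1+\mathsf G_0B)^{-1}$. Then $T-T_0=-T(\mathsf G-\mathsf G_0)T_0$. Also $T_0=B-B\Psi B$, where
\[
\Psi=(\mathsf G_0^{-1}+B)^{-1}=
\begin{pmatrix}\psi_x(\zeta_y)&-t\zeta_y\psi_x(\zeta_y)\\-t\zeta_y\psi_x(\zeta_y)&\psi_y(\zeta_x)\end{pmatrix}.
\]
Comparing the identity $\Psi=\mathsf G_0-\mathsf G_0T_0\mathsf G_0$ with \eqref{e:lead}, we find
\[
(T_0)_{xx}=-\tau_x(\zeta_y),\qquad(T_0)_{yy}=-\tau_y(\zeta_x).
\]

Suppose that the six numbers $G_{xx}$, $G_{yy}$, $\zeta_x$, $\zeta_y$, $\psi_x(\zeta_y)$, $\psi_y(\zeta_x)$ have modulus at most $M$. Then $\|T_0\|\le c_1M^2$ for an absolute constant $c_1$. Call the pair $(x,y)$ \emph{regular} if in addition $xy$ is closed and $|G_{xy}|\le(2c_1M^2)^{-1}$. By \eqref{e:avg} and Markov's inequality,
\[
\sum_yq(x,y)\,\PP((x,y)\text{ is not regular})\le C\bigl(u(z)+p^*+M^2\kappa\bigr).
\]
By \eqref{e:triv}, the pairs that are not regular contribute an acceptable amount to \eqref{e:I}.

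For a regular pair, $\|T\|\le CM^2$ and $\|T-T_0\|\le CM^4|G_{xy}|$. In \eqref{e:edge} we replace $T_{xx}$ and $T_{yy}$ by the corresponding entries of $T_0$. By \eqref{e:basic} this changes $\Phi$ by at most $CM^5|G_{xy}|/\eta$. The increment of $G_{oo}$ becomes $\alpha_1+\alpha_2+\alpha_3$, where
\[
\alpha_1=\tau_x(\zeta_y)G_{ox}^2,\qquad\alpha_2=\tau_y(\zeta_x)G_{oy}^2,\qquad\alpha_3=-2T_{xy}G_{ox}G_{oy}.
\]
Write the differential of $f$ at $G_{oo}$ as $\alpha\mapsto\re(\phi_o\alpha)$, so that $|\phi_o|\le C$. We claim that
\begin{multline}\label{e:taylor}
\bigl|f(G_{oo}+\alpha_1+\alpha_2+\alpha_3)-f(G_{oo}+\alpha_1)-f(G_{oo}+\alpha_2)+f(G_{oo})-\re(\phi_o\alpha_3)\bigr|\\
\le CM^3\bigl(|G_{ox}|^2|G_{oy}|+|G_{ox}||G_{oy}|^2\bigr).
\end{multline}
By symmetry we may assume that $|G_{oy}|\le|G_{ox}|$. Let $\omega=|\alpha_1|+|\alpha_2|+|\alpha_3|\le CM^2|G_{ox}|^2$. Within distance $\omega$ of $G_{oo}$, the differential of $f$ varies by at most $C\min(1,\omega)\le C\sqrt\omega\le CM|G_{ox}|$. Apply this to the differences
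\[
f(G_{oo}+\alpha_1+\alpha_2+\alpha_3)-f(G_{oo}+\alpha_1)\quad\text{and}\quad f(G_{oo}+\alpha_2)-f(G_{oo}).
\]
Since $|\alpha_2|+|\alpha_3|\le CM^2|G_{ox}||G_{oy}|$, we obtain \eqref{e:taylor}.

Now sum over $o$. The terms $\phi_o\alpha_3$ sum to $-2T_{xy}Q_{xy}$, where $Q=G\diag(\phi)G$. This matrix does not depend on $x,y$ and has norm at most $C/\eta^2$. So for regular pairs,
\begin{multline*}
|D_{xy}-F_x(\zeta_y)-F_y(\zeta_x)|\le\frac{CM^5}\eta|G_{xy}|+CM^2|Q_{xy}|\\
+CM^3\sum_o\bigl(|G_{ox}|^2|G_{oy}|+|G_{ox}||G_{oy}|^2\bigr).
\end{multline*}
Average over $y$ with the weights $q(x,y)$. By \eqref{e:avg}, the averages of $|G_{xy}|$ and $|G_{oy}|$ are at most $\kappa$, and that of $|Q_{xy}|$ is at most $C\kappa/\eta$. Moreover $\sum_o|G_{ox}|^2\le M/\eta$ for regular pairs. The last term is handled in the same way by averaging over $x$. This proves \eqref{e:I}.

\emph{Proof of \eqref{e:II}.} Let $\chi:\C\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $\{|\zeta|\le M\}$ and to $0$ on $\{|\zeta|\ge2M\}$. On $\overline{\C_+}$ define
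\[
\widetilde F(\zeta)=\one\{|G_{xx}|\le M\}\,\chi(\zeta)\,\chi(\psi_x(\zeta))\,F_x(\zeta).
\]
By \eqref{e:triv}, replacing $F_x$ by $\widetilde F$ in \eqref{e:II} costs at most $Cu(z)/\eta$. From \eqref{e:lead},
\[
\psi_x'=t^2\psi_x^2,\qquad\tau_x'=t^2(1+\sigma\psi_x)^2 .
\]
On the support of $\widetilde F$ these derivatives are at most $CM^4$ in modulus, and $\sum_o|G_{ox}|^2\le M/\eta$. Hence $\widetilde F$ is $CM^5/\eta$-Lipschitz.

Let $\varrho=\kappa^{1/4}$, and interpolate $\widetilde F$ bilinearly on the square grid of mesh $\varrho$ in $\overline{\C_+}$. The uniform error is at most $CM^5\varrho/\eta$. The interpolant is a linear combination of at most $C(M/\varrho)^2$ \emph{deterministic} tent functions, with random coefficients bounded by $C/\eta$. Lemma \ref{L:conc} applies to each tent function with $\ell=C/\varrho$, and each $\zeta_y$ has law $\mu$. Therefore
\[
\E\Bigl|\sum_yq(x,y)\widetilde F(\zeta_y)-\int\widetilde F\,d\mu\Bigr|
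\le\frac C\eta\Bigl(M^5\varrho+\frac{M^2}{\varrho^2}\cdot\frac{M^2\kappa}{\varrho}\Bigr)\le\frac C\eta M^5\kappa^{1/4}.
\]
This proves \eqref{e:II}.
\end{proof}

\subsection{Step 2: Raising the Damping}

The next lemma shows that sparse absorbing leads can take the place of a uniform damping.

\begin{lemma}\label{L:raise}
Let $\cS$ and $\cS'$ have lead intensity $\Lambda$ and differ only in their dampings, which satisfy $\eta<\eta'$. There is an error function $u$ of size $C\eta'$ such that, for all $z\in\cR$ and all test functions $f$,
\[
|\E_\cS f-\E_{\cS'}f|\le\frac{u(z)}{\im z+\Lambda\{\zeta(z)\in\cG\}} .
\]
\end{lemma}

\begin{proof}
Consider any damping between $\eta$ and $\eta'$. The derivative of $G$ with respect to the damping is $iG^2$. So the derivative of $\E f(G_{00})$ has modulus at most $CY$, where
\[
Y:=\E\sum_x\one\{|G_{00}|\le\lambda\}|G_{0x}|^2=\E\sum_x\one\{|G_{xx}|\le\lambda\}|G_{0x}|^2 .
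\]
The equality follows from translation invariance and the symmetry of $G$.

Let $G^{x,\zeta}$ be the matrix obtained by attaching an extra lead $\zeta$ at $x$. Ward's identity \eqref{e:ward} and the Mecke formula for Poisson processes give
\[
\E\im G_{00}\ge t^2\im z\,\sum_x\E|G_{0x}|^2+t^2\sum_x\int\im\zeta(z)\;\E\bigl|G^{x,\zeta}_{0x}\bigr|^2\,\Lambda(d\zeta).
\]
If $\zeta(z)\in\cG$ and $|G_{xx}|\le\lambda$, then $\im\zeta(z)\ge a$, and \eqref{e:lead} gives $|G^{x,\zeta}_{0x}|\ge|G_{0x}|/C$. Hence
\[
\bigl(\im z+\Lambda\{\zeta(z)\in\cG\}\bigr)\,Y\le C\,\E\im G_{00}.
\]
We take $u$ to be $C$ times the integral of $\E\im G_{00}$ over dampings in $[\eta,\eta']$. It has size $C\eta'$ by Lemma \ref{L:res}.
\end{proof}

\subsection{Step 3: Assembling the Estimates}

\begin{proof}[Proof of Theorem \ref{T:chain}]
For $k\ge0$ put
\[
J_k(x)=\beta|x|^{-s}\one\{r_k\le|x|<2r_k\},\qquad\lambda_k=\sum_xJ_k(x),\qquad q_k(x,y)=\frac{J_k(y-x)}{\lambda_k}.
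\]
Up to factors depending only on $d$, we have $\lambda_k\asymp\beta r_k^{d-s}$ and $\max q_k\asymp r_k^{-d}$. Take $K$ so large that $\lambda':=\sum_{k\le K}\lambda_k\ge\lambda-1$. Our parameters are
\begin{equation}\label{e:param}
\gamma=\frac{3d/2-s_1}{50},\qquad\eta_k=\beta r_k^{d-s-\gamma},\qquad M_k=r_k^{2\gamma}.
\end{equation}
Let $\kappa_k=\eta_k^{-1}(\max q_k)^{1/2}$. Since $\beta\ge1/\lambda$ and $\lambda_k\le\lambda$,
\begin{equation}\label{e:sizes}
\frac{\lambda_k}{\eta_k}\le Cr_k^{\gamma},\qquad
\frac{\eta_k}{\lambda_{k+1}}\le Cr_k^{-\gamma},\qquad
\kappa_k\le Cr_k^{-49\gamma},\qquad\max J_k\le Cr_k^{-d}.
\end{equation}
If $C_0$ is large, then $\eta_k\le1/\lambda$ and $\kappa_k\le1$ for all $k$.

\emph{Construction.} Starting from $\cS_0$, we treat the scales $k=K,K-1,\dots,0$ in turn. If $k<K$, we first raise the damping from $\eta_{k+1}$ to $\eta_k$. We then remove the edges of scale $k$ in many equal steps.

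Before a step, the pairs of scale $k$ are open with probability $1-e^{-jhq_k(x,y)}$ for some integer $j\ge1$, where $h$ is the step size and initially $jh=\lambda_k$. Let $\cS$ be the system with $j$ replaced by $j-1$. The current system is then $\cS^{\rm edge}$, and we move to $\cS^{\rm lead}$. We call $\cS$ an \emph{auxiliary} system.

Let $\cS_*$ be the last system reached, and let $\mathfrak S$ consist of all the systems encountered, including the auxiliary ones. Property (2) holds by construction. Note that the construction does not depend on $z$ or $f$.

\emph{Errors.} Apply Lemma \ref{L:trade} with $M=M_k$ to the steps of scale $k$, whose sizes $h$ sum to $\lambda_k$. Apart from the terms $Ch^2n^2$, their errors add up to at most
\[
Cr_k^{\gamma}\bigl(r_k^{10\gamma-49\gamma/4}+r_k^{-d}\bigr)+u_k(z)\le Cr_k^{-\gamma}+u_k(z),
\]
where $u_k$ is an error function of size $Cr_k^\gamma/M_k=Cr_k^{-\gamma}$. We choose the step sizes so small that the terms $Ch^2n^2$ total at most $\lambda^{-6}$ over all scales. We also require that $|\E_\cS f-\E_{\cS^{\rm edge}}f|\le\lambda^{-6}$ for each auxiliary system, which is possible since this difference is at most $Chn$.

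Next consider the raising of the damping to $\eta_k$. Suppose that at this moment
\begin{equation}\label{e:absorb}
\im z+\Lambda\{\zeta(z)\in\cG\}\ge\lambda_{k+1}/\lambda .
\end{equation}
By Lemma \ref{L:raise} and \eqref{e:sizes}, the change in $\E f$ is then at most $u_k'(z)$, where $u'_k$ is an error function of size $Cr_k^{-\gamma}$.

We have $\sum_kr_k^{-\gamma}\le CL^{-\gamma}$. We can therefore fix $C_0=C_0(d,s_1)$ so that the terms $Cr_k^{-\gamma}$ sum to at most $\lambda^{-6}$, and so that $u=\sum_k(u_k+u_k')$ has size $\lambda^{-6}$. Let
\[
\cB_K=\{E:\sup_{\theta>0}u(E+i\theta)>\lambda^{-3}\}.
\]
Property (1) follows from \eqref{e:max} and the definition of an error function.

Now let $z\in\cR$ with $\re z\notin\cB_K$. For as long as \eqref{e:absorb} has held at each raising of the damping, any two systems constructed so far satisfy
\begin{equation}\label{e:sofar}
|\E_\cS f-\E_{\cS'}f|\le4\lambda^{-6}+\lambda^{-3}\le\lambda^{-2}.
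\end{equation}
It remains to verify \eqref{e:absorb}. It is immediate if $\im z=1$.

Suppose instead that $X_K(z)\le a/10$. Take a test function $0\le f_0\le1$ that equals $1$ within distance $a$ of $m(z)$ and vanishes beyond distance $2a$. Then $\E_{\cS_0}f_0\ge9/10$. By \eqref{e:sofar}, every system constructed so far has $|G_{00}-m|\le2a$ with probability at least $1/2$. On that event $|\zeta_0-G_{00}|\le a$, because $b_0\le1/\lambda$, and so $\zeta_0\in\cG$. Hence every lead law used so far gives mass at least $1/2$ to $\{\zeta(z)\in\cG\}$. After scale $k+1$ has been treated, we thus have $\Lambda\{\zeta(z)\in\cG\}\ge\lambda_{k+1}/2$, which implies \eqref{e:absorb}. Induction on the scales proves (3).
\end{proof}

\section{A Stability Estimate}\label{S:stab}

From now on $o(1)$ denotes a deterministic quantity that tends to $0$ with $\eps$ when $d,s_1,\delta$ are fixed. It is uniform in $K$, in $z$, in the system, and over all models satisfying \eqref{e:hyp}. We write $\xi\approx\xi'$ if $\E[|\xi-\xi'|\wedge1]=o(1)$.

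\begin{lemma}\label{L:stab}
Let $z\in\cR$ with $\re z\notin\cB_K$. If $\im z=1$ or $X_K(z)\le a/10$, then $X_K(z)=o(1)$.
\end{lemma}

\begin{proof}
We work in $\cS_*$, and identify $\bar\mu$ with the law of $\zeta(z)$. Put $R=4/a$. If $\im z=1$, let $\mathcal E_x$ be the event that $x$ has at least $\lambda/4$ leads. Otherwise, let it be the event that $x$ has at least $\lambda/4$ leads with values in $\cG$. By Theorem \ref{T:chain} and a Poisson tail bound, $\PP(\mathcal E_x^c)\le e^{-c\lambda}$ for an absolute constant $c>0$. On $\mathcal E_x$ we have $\im S_x\ge1/R$.

In particular, \eqref{e:basic} gives $|G_{00}|\le R$ on $\mathcal E_0$. Apply Theorem \ref{T:chain}(3) to a test function with values in $[0,1]$ that equals $1$ on $\{|\zeta|\le R\}$ and vanishes outside $\{|\zeta|\le R+1\}$. It shows that $\PP(|G_{00}|>R+1)\le2\lambda^{-2}$ in every system of $\mathfrak S$. When $|G_{00}|\le R+1$ we have $\zeta_0=G_{00}+o(1)$. Hence
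\[
\bar\mu\{|\zeta|>R+2\}\le2\lambda^{-2}.
\]
Define
\[
g=\int_{|\zeta|\le R+2}\zeta\,\bar\mu(d\zeta),\qquad g'=-\frac1{z+g}.
\]
Either $\im z=1$ or $\im g\ge a/2$. In both cases $\im(z+g)\ge1/R$, and so $|g'|\le R$.

With probability at least $1-2/\lambda$, all leads at $0$ have modulus at most $R+2$. The sum of $t^2\zeta$ over the leads at $0$ that obey this bound has mean $g\lambda'/\lambda$ and variance at most $(R+2)^2/\lambda$. By \eqref{e:hyp} we also have $w_0\approx1$ and $|tV_0|\le\eps$. It follows that $S_0\approx z+g$.

Let $G^{(0)}$ be the inverse of $tA-\diag S$ with the row and column of $0$ deleted. Schur's formula gives
\[
-\frac1{G_{00}}=S_0+t^2\sum_{y,y'\sim0}G^{(0)}_{yy'} ,
\]
where the sum is over the neighbors of $0$ in $\cS_*$. Let $\Gamma=\diag(\im S_y)_{y\ne0}$. The matrix $\Gamma^{1/2}G^{(0)}\Gamma^{1/2}$ has the form $(W-i)^{-1}$ with $W$ real symmetric, so its norm is at most $1$. Therefore
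\[
\Bigl|t^2\sum_{y,y'\sim0}G^{(0)}_{yy'}\Bigr|\le t^2\sum_{y\sim0}\frac1{\im S_y}.
\]
The mean number of neighbors is at most $\eps\lambda$, and the leads are independent of the edges. So with probability $1-o(1)$ every neighbor $y$ satisfies $\mathcal E_y$, and on this event the right side has mean at most $R\eps$. We conclude that $G_{00}\approx g'$ in $\cS_*$.

Apply Theorem \ref{T:chain}(3) to a translate by $g'$ of a fixed bump function which attains its maximum only at its center. This shows that $G_{00}\approx g'$, and hence $\zeta_0\approx g'$, in every system of $\mathfrak S$. Since $\bar\mu$ is a mixture of the laws of $\zeta_0$, it follows that $g=g'+o(1)$. Thus
\[
(g-m)(g-1/m)=g^2+zg+1=(z+g)(g-g')=o(1).
\]
Now $\im g\ge0$ and $\im(1/m)\le-4a$, so $|g-1/m|\ge4a$. Hence $g=m+o(1)$, and $G_{00}\approx m$ in $\cS_0$.
\end{proof}

\begin{corollary}\label{C:law}
If $\eps$ is small enough, then $X_K(z)=o(1)$ for all $z\in\cR$ with $\re z\notin\cB_K$.
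\end{corollary}

\begin{proof}
Take $\eps$ so small that the bound in Lemma \ref{L:stab} is at most $a/20$. Fix $E\notin\cB_K$ with $|E|\le2-\delta$. The function $\theta\mapsto X_K(E+i\theta)$ is continuous on $(0,1]$ and is at most $a/20$ at $\theta=1$. By the lemma it takes no value in $(a/20,a/10]$. So it is at most $a/20$ throughout, and the lemma applies for every $\theta\in(0,1]$.
\end{proof}

\section{Proof of Theorems \ref{T:ac} and \ref{T:trans}}\label{S:proofs}

\subsection{Passing to Infinite Volume}

We return to $\Z^d$, and define $w_x$ as before from the degrees in the LRP graph. In case (P) we identify $\HH$ with the unitarily equivalent bounded operator $tw^{-1/2}Aw^{-1/2}$ on $\ell^2(\Z^d)$. In case (H) we use the fact that the adjacency operator of a unimodular random graph is almost surely essentially self-adjoint on the finitely supported functions \cite{Bor}. Since $V$ is bounded, the same is true of $\HH$. Put
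\[
G_{xy}(z)=(w_xw_y)^{-1/2}\langle\delta_x,(\HH-z)^{-1}\delta_y\rangle,\qquad
X(z)=\E\bigl[|G_{00}(z)-m(z)|\wedge1\bigr].
\]
Thus $w_0G_{00}$ is the Stieltjes transform of $\nu$.

Identify $\T$ with a box centered at $0$. Couple $\cS_0$ to the infinite model by using the same potential, and the same edges apart from those that wrap around the torus. Almost surely, for each $x$, the edges at $x$ agree for all large $K$. The finite volume operators therefore converge to $\HH$ on a core, and hence in the strong resolvent sense. The damping changes $G_{00}(z)$ by at most $\eta_K\lambda^2/(\im z)^2$, which tends to $0$. So $X_K(z)\to X(z)$ for every $z\in\C_+$.

Let $I=[-2+\delta,2-\delta]$. Corollary \ref{C:law} and Theorem \ref{T:chain}(1) give $\int_IX(E+i\theta)\,dE=o(1)$, uniformly in $\theta\in(0,1]$. Stieltjes transforms have finite boundary values almost everywhere. By Fubini's theorem and bounded convergence,
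\begin{equation}\label{e:bdry}
\int_IX(E+i0)\,dE=o(1).
\end{equation}
Under (D) the sets $\cB_K$ are empty, and so $X(E+i0)\le a/10$ for almost every $E\in I$.

\subsection{Absolutely Continuous Spectrum}

\begin{proof}[Proof of Theorem \ref{T:ac}]
The absolutely continuous part of $\nu$ has density $\pi^{-1}w_0\im G_{00}(E+i0)$, and $\rho_{\rm sc}$ has density $\pi^{-1}\im m(E+i0)\le\pi^{-1}$. Hence
\begin{align*}
\|\nu-\rho_{\rm sc}\|_{\rm TV}&=\frac1\pi\int_{-2}^2\bigl(\im m-w_0\im G_{00}\bigr)_+\,dE\\
&\le\frac{2\delta}\pi+\frac1\pi\int_I\bigl(|w_0G_{00}-m|\wedge1\bigr)\,dE .
\end{align*}
Since $w_0\approx1$, equation \eqref{e:bdry} shows that the expectation is at most $2\delta/\pi+o(1)\le\delta$.

Let $\Sigma=\{E\in I:X(E+i0)\le a/10\}$. By \eqref{e:bdry} its measure is at least $4-3\delta$ when $\eps$ is small. For $E\in\Sigma$ we have $\im G_{00}(E+i0)>0$ with positive probability. By ergodicity, almost surely some vertex $x$ has $0<\im G_{xx}(E+i0)<\infty$. This vertex lies in $\mathcal C^\infty$, because on a finite cluster $G_{xx}$ is a real rational function. Fubini's theorem completes the proof.
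\end{proof}

\begin{proof}[Proof of Theorem \ref{T:trans}(1)]
Under (D), the set $\Sigma$ has full measure in $I$. To pass from this to purity we follow Jak\v si\'c and Last \cite{JL}.

Fix the graph and distinct vertices $x,y\in\mathcal C^\infty$. The block $\mathsf G$ of $G$ on $\{x,y\}$ satisfies
\[
\mathsf G(z)^{-1}=t\diag(V_x,V_y)-U(z),
\]
where $U$ is an analytic symmetric matrix that does not depend on $V_x,V_y$ and has $\im U\ge0$. We have $\langle\delta_x,\HH^k\delta_y\rangle>0$ when $k$ is the graph distance from $x$ to $y$. So $G_{xy}$, and hence $U_{xy}$, does not vanish identically. Since $U_{xy}$ is a difference of two Herglotz functions, it is of bounded type. Thus for almost every $E$ the limit $U=U(E+i0)$ exists and has $U_{xy}\ne0$.

Fix such an $E$. For almost every $(V_x,V_y)$ the matrix $t\diag(V_x,V_y)-U$ is invertible, and then $\im\mathsf G=\mathsf G^*(\im U)\mathsf G$. If $\im G_{xx}>0$, it follows that $\im U\ne0$. The column of $\mathsf G$ indexed by $y$ is a nonzero multiple of $(U_{xy},\,tV_x-U_{xx})$. Different values of $V_x$ give linearly independent vectors, so this column lies in the kernel of $\im U$ for at most one value of $V_x$. Hence, for almost every $E$, almost surely, $\im G_{xx}(E+i0)>0$ implies $\im G_{yy}(E+i0)>0$.

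Consequently, almost surely, every $y\in\mathcal C^\infty$ has $0<\im G_{yy}(E+i0)<\infty$ for almost every $E\in I$. In particular $I$ lies in the spectrum. Write $1/G_{yy}=tV_y-U_y(z)$, where $U_y$ does not depend on $V_y$. Let $Z$ be the set of $E\in I$ at which $U_y$ does not have a finite boundary value with positive imaginary part. It is a Lebesgue null set that does not depend on $V_y$.

Let $\nu_y$ be the spectral measure of $\delta_y$. Its singular part is carried by the energies at which $|G_{yy}(E+i\theta)|\to\infty$, and those in $I$ belong to $Z$. The spectral averaging formula \cite{SW} gives $\int\nu_y(Z)\,dV_y=|Z|/t=0$. So almost surely every $\nu_y$ with $y\in\mathcal C^\infty$ is absolutely continuous on $I$.
\end{proof}

\subsection{Localization at High Energy}

\begin{proof}[Proof of Theorem \ref{T:trans}(2)]
Here $G$ is the resolvent of the restriction of $\HH$ to a finite box containing $0$, at $z=E+i\theta$ with $\theta>0$. Constants may depend on the model, but not on the box, on $z$, or on the vertices involved. Let $\varphi(x)=\E|G_{0x}|^{1/8}$. We claim that
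\begin{equation}\label{e:frac}
\E\bigl[\one\{xy\text{ is open}\}|G_{0y}|^{1/8}\bigr]\le Cp_{x,y}\bigl(\varphi(x)+\varphi(y)\bigr).
\end{equation}
This is clear if $p_{x,y}\ge1/2$. Otherwise, let $G^+$ and $G^-$ be the resolvents with $xy$ open and closed. Then
\begin{equation}\label{e:res}
G^+_{0y}=G^-_{0y}-tG^-_{0x}G^+_{yy}-tG^-_{0y}G^+_{xy}.
\end{equation}
Let $\E'$ denote expectation over $V_x,V_y$ only. The a priori bound of Aizenman and Molchanov \cite{AM}, valid for a bounded density of bounded support, gives
\[
\E'|G^+_{yy}|^{1/4}+\E'|G^+_{xy}|^{1/4}\le C .
\]

By Cramer's rule, each entry of $G^-$ is a ratio $Q_1/Q_2$ of polynomials of degree at most one in each of $V_x$ and $V_y$. For such a polynomial $Q\ne0$, let $\|Q\|$ be the largest modulus of a coefficient. Then $|Q|\le C\|Q\|$. Integrating over one variable at a time shows that $|Q|\le r\|Q\|$ has probability at most $C\sqrt r$. Therefore
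\[
\bigl(\E'|Q_1/Q_2|^{1/4}\bigr)^{1/2}\le C\bigl(\|Q_1\|/\|Q_2\|\bigr)^{1/8}\le C\,\E'|Q_1/Q_2|^{1/8}.
\]
Applying Cauchy--Schwarz to the last two terms of \eqref{e:res}, we get
\[
\E|G^+_{0y}|^{1/8}\le C\bigl(\E|G^-_{0x}|^{1/8}+\E|G^-_{0y}|^{1/8}\bigr).
\]
The edge is closed with probability at least $1/2$, so the right side is at most $2C(\varphi(x)+\varphi(y))$. This proves \eqref{e:frac}.

We have $(tV_x-z)G_{0x}=\one\{x=0\}-t\sum_{y\sim x}G_{0y}$ and $|tV_x|\le1$. Take the power $1/8$, use \eqref{e:frac}, and sum over $x$. For $|E|>1$ this gives
\[
(|E|-1)^{1/8}\sum_x\varphi(x)\le1+C\sum_x\varphi(x).
\]
So there is $E_0$ such that $\sum_x\varphi(x)\le1$ for all $|E|>E_0$. By Fatou's lemma the same bound holds in infinite volume. The sum $\sum_x|G_{0x}(E+i\theta)|^2$ increases as $\theta\downarrow0$, and its power $1/16$ has mean at most $1$. Its limit is thus almost surely finite for each $|E|>E_0$.

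The Simon--Wolff criterion \cite{SW} states that if this limit is finite for almost every $E$ in a Borel set, then the spectral measure of $\delta_0$ is pure point on that set for Lebesgue almost every value of $V_0$. By translation invariance, the spectrum of $\HH$ in $\{|E|>E_0\}$ is almost surely pure point.

Finally, opening finitely many edges at the origin shows that, for every $k$, the origin lies in $\mathcal C^\infty$ and has degree at least $k$ with positive probability. By ergodicity, $\mathcal C^\infty$ has vertices of arbitrarily large degree. So $\HH$ is unbounded on $\mathcal C^\infty$, and its spectrum there meets $\{|E|>E_0\}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AAT} R. Abou-Chacra, P. W. Anderson and D. J. Thouless. A selfconsistent theory of localization. \emph{J. Phys. C} 6, 1973.
\bibitem{AKN} M. Aizenman, H. Kesten and C. M. Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.} 111, 1987.
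\bibitem{AM} M. Aizenman and S. Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. \emph{Comm. Math. Phys.} 157, 1993.
\bibitem{AW} M. Aizenman and S. Warzel. Resonant delocalization for random Schr\"odinger operators on tree graphs. \emph{J. Eur. Math. Soc.} 15, 2013.
\bibitem{AB} A. Arras and C. Bordenave. Existence of absolutely continuous spectrum for Galton--Watson random trees. \emph{Comm. Math. Phys.} 403, 2023.
\bibitem{ASV} S. Ayadi, F. Schwarzenberger and I. Veseli\'c. Uniform existence of the integrated density of states for randomly weighted Hamiltonians on long-range percolation graphs. \emph{Math. Phys. Anal. Geom.} 16, 2013.
\bibitem{BT} N. Berger and Y. Tokushige. Scaling limits for random walks on long range percolation clusters. arXiv:2403.18532.
\bibitem{Bor} C. Bordenave. Spectrum of random graphs. In \emph{Advanced Topics in Random Matrices}, Panoramas et Synth\`eses 53, 2017.
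\bibitem{BG} C. Bordenave and A. Guionnet. Localization and delocalization of eigenvectors for heavy-tailed random matrices. \emph{Probab. Theory Related Fields} 157, 2013.
\bibitem{BSV} C. Bordenave, A. Sen and B. Vir\'ag. Mean quantum percolation. \emph{J. Eur. Math. Soc.} 19, 2017.
\bibitem{CCK} V. H. Can, D. A. Croydon and T. Kumagai. Spectral dimension of simple random walk on a long-range percolation cluster. arXiv:2111.00718.
\bibitem{CCFST} J. T. Chayes, L. Chayes, J. R. Franz, J. P. Sethna and S. A. Trugman. On the density of states for the quantum percolation problem. \emph{J. Phys. A} 19, 1986.
\bibitem{CS1} N. Crawford and A. Sly. Heat kernel upper bounds on long range percolation clusters. arXiv:0907.2434.
\bibitem{CS2} N. Crawford and A. Sly. Simple random walk on long-range percolation clusters II: scaling limits. \emph{Ann. Probab.} 41, 2013.
\bibitem{ESY} L. Erd\H os, B. Schlein and H.-T. Yau. Local semicircle law and complete delocalization for Wigner random matrices. \emph{Comm. Math. Phys.} 287, 2009.
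\bibitem{FL} S. Franz and M. Leone. Replica bounds for optimization problems and diluted spin systems. \emph{J. Stat. Phys.} 111, 2003.
\bibitem{GKN} A. Gandolfi, M. S. Keane and C. M. Newman. Uniqueness of the infinite component in a random graph with applications to percolation and spin glasses. \emph{Probab. Theory Related Fields} 92, 1992.
\bibitem{JL} V. Jak\v si\'c and Y. Last. Spectral structure of Anderson type Hamiltonians. \emph{Invent. Math.} 141, 2000.
\bibitem{Klein} A. Klein. Extended states in the Anderson model on the Bethe lattice. \emph{Adv. Math.} 133, 1998.
\bibitem{Lev} L. S. Levitov. Delocalization of vibrational modes caused by electric dipole interaction. \emph{Phys. Rev. Lett.} 64, 1990.
\bibitem{MFDQS} A. D. Mirlin, Y. V. Fyodorov, F.-M. Dittes, J. Quezada and T. H. Seligman. Transition from localized to extended eigenstates in the ensemble of power-law random banded matrices. \emph{Phys. Rev. E} 54, 1996.
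\bibitem{SW} B. Simon and T. Wolff. Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians. \emph{Comm. Pure Appl. Math.} 39, 1986.
\bibitem{vSW} P. von Soosten and S. Warzel. Delocalization and continuous spectrum for ultrametric random operators. \emph{Ann. Henri Poincar\'e} 20, 2019.
\bibitem{YY} H.-T. Yau and J. Yin. Delocalization of one-dimensional random band matrices. arXiv:2501.01718.
\end{thebibliography}

\end{document}
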